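# Grothendieck pairs of type $F_n$ and their decision problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct residually finite groups $P<G$ such that the inclusion induces an isomorphism of profinite completions, $G$ is a CAT(0) group with a finite classifying space, and $P$ is of type $F_n$ and has unsolvable conjugacy problem. The isomorphism problem for Grothendieck pairs of type $F_n$ is also unsolvable. The tool is a functor that raises finiteness length while preserving residual finiteness and profinite isomorphisms.

## 1. Introduction

A *Grothendieck pair* is an inclusion $u:P\hookrightarrow G$ of finitely generated residually finite groups such that $\hat u:\hat P\to\hat G$ is an isomorphism. A group is of *type $F_n$* if it has a classifying space with finite $n$-skeleton, and of *type $F$* if it has a finite classifying space. Type $F_2$ means finitely presented. For $n\ge2$, type $F_n$ is equivalent to finite presentability together with the homological condition $FP_n$.

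### Previous results

Proper Grothendieck pairs were found by Platonov and Tavgen' [PT], and finitely presented ones by Bridson and Grunewald [BG].

Bridson [B1, Theorem A] constructed finitely presented pairs in which the conjugacy problem is unsolvable in $P$ and solvable in quadratic time in $G$. He also showed that one cannot decide whether $P\cong G$ [B1, Theorem B]. In the first of these theorems, Cotton-Barratt and Wilton [CW] made $G$ conjugacy separable, and Bridson and Reid [BR] made it residually torsion-free nilpotent. Bridson and Wilton [BW] showed that one cannot decide whether a monomorphism of finitely presented residually finite groups is a Grothendieck pair.

All these theorems give subgroups $P$ of type $F_2$. I know of no earlier proper Grothendieck pair in which both groups were shown to be of type $F_3$. Lubotzky's groups with different finiteness lengths [Lu] have profinite completions that are only abstractly isomorphic. In Echtler's pairs with $H_n(P)$ infinitely generated [E], the group $P$ is not of type $FP_2$.

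Without residual finiteness, higher embedding theorems were proved in 2026. Extending Leary's theorem for $FP_2$ [Le], every countable group embeds in a group of type $FP_n$, and every finitely presented group embeds in one of type $F_n$ [EC]. As reported in [EC], OpenAI improved the latter to $F_\infty$. These statements give no control of finite quotients.

### New results

Fix any $n\ge2$.

**Theorem A.** *There is a Grothendieck pair $P<G$ such that:*

1. *$G$ is the fundamental group of a finite non-positively curved piecewise Euclidean complex. In particular it is of type $F$ and has solvable conjugacy problem.*
2. *$P$ is of type $F_n$ but not of type $FP_{n+1}$.*
3. *The conjugacy problem in $P$ and the membership problem for $P$ in $G$ are unsolvable.*

**Theorem B.**

1. *There is a recursive sequence of Grothendieck pairs $P_i\le G_i$, with $G_i$ of type $F$ given by a finite presentation and $P_i$ of type $F_n$ given by generators, such that the sets $\{i:P_i=G_i\}$ and $\{i:P_i\cong G_i\}$ coincide and are not recursive.*
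2. *There is a recursive sequence of monomorphisms $u_i$ between residually finite groups of type $F_n$, all given by finite presentations, such that $\{i:\hat u_i\text{ is an isomorphism}\}$ is not recursive.*

**Theorem C.** *Every finitely presented residually finite group embeds in a residually finite group of type $F_n$. Every finitely generated residually finite group embeds in a residually finite group of type $FP_n$. The embeddings preserve non-conjugacy and induce injections of profinite completions.*

Theorems A and B(1) raise the finiteness in Bridson's two theorems from $F_2$ to every $F_n$. There are two limitations. I prove that the conjugacy problem in $G$ is solvable, but I do not retain Bridson's quadratic time bound. Also, the pair depends on $n$, and I do not obtain type $F_\infty$.

### Method

We attach a group $\Phi(\lambda)\supset H$ to each homomorphism $\lambda:H\to L$. It is built from products of copies of $H$, glued along factors and diagonals in the pattern of a cubic graph. The first obstruction to finiteness defines a flow on this graph, and conservation of flow makes the obstruction vanish. Large girth gives negative curvature, and sparse cuts in the graph give residual finiteness.

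Cancelling homology classes by means of commuting copies and diagonals goes back at least to [BDH]. In view of [EC], I claim no priority for raising finiteness length as such. The contribution is to do so compatibly with finite quotients and non-positive curvature. The use of mod 2 homology covers to produce cuts is borrowed from the theory of walls [W2]. The starting pair in §7 is a variant of Bridson's.

## 2. The functor $\Phi$

Start with the graph that has one black vertex, one white vertex, and three edges between them, coloured $a,b,c$. Since free groups are residually finite, it has a finite connected cover $K_0$ of girth at least 12. Let $K\to K_0$ be the cover corresponding to the kernel of $\pi_1K_0\to H_1(K_0;\mathbb Z/2)$.

Then $K$ is a finite bipartite graph of girth at least 12, with one edge of each colour at each vertex. It has the following property.

**(Cut)** *For each edge $e$ there is a partition of the vertices into two sets such that $e$ joins the two sets, and any two distinct edges joining them have midpoints at distance at least 12.*

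Indeed, let $\bar e$ be the image of $e$ in $K_0$. Every closed path in $K$ crosses the preimage of $\bar e$ an even number of times, so this preimage is the set of edges joining the two sides of a partition. A geodesic between two of its midpoints projects to an essential loop in $K_0$, which has length at least 12.

Fix an edge of colour $c$, with black end $v_0$ and white end $v_1$. Given a homomorphism $\lambda:H\to L$, put
$$A_{v_0}=H\times H\times H,\qquad A_{v_1}=H\times H\times L,\qquad A_v=H\times H\quad(v\ne v_0,v_1).$$
For an edge $e$ at $v$, define the embedding $j_{v,e}:H\to A_v$ by sending $h$ to the following element.

| colour of $e$ | $v\neq v_0,v_1$ | $v=v_0$ | $v=v_1$ |
|---|---|---|---|
| $a$ | $(h,1)$ | $(h,1,1)$ | $(h,1,1)$ |
| $b$ | $(1,h)$ | $(1,h,1)$ | $(1,h,1)$ |
| $c$ | $(h,h)$ | $(h,h,h)$ | $(h,h,\lambda(h))$ |

An *$H$-factor* is the inclusion $\kappa:H\to A_v$ of any displayed direct factor other than the last factor of $A_{v_1}$. Let $\iota$ denote the third factor of $A_{v_0}$.

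**Definition.** The group $\Phi(\lambda)$ is generated by the groups $A_v$ and a letter $t_\kappa$ for each $H$-factor $\kappa$, including $\kappa=\iota$, subject to
$$j_{v,e}(h)=j_{w,e}(h)\quad(e=vw),\qquad t_\kappa\,\kappa(h)\,t_\kappa^{-1}=\iota(h)\qquad(h\in H).\tag{1}$$

It suffices to impose (1) on generators of $H$. So finite presentations of $H$ and $L$, together with $\lambda$, effectively give a finite presentation of $\Phi(\lambda)$.

A *morphism* $\lambda\to\lambda'$ is a pair of homomorphisms $\phi:H\to H'$ and $\psi:L\to L'$ with $\psi\lambda=\lambda'\phi$. It induces a homomorphism $\Phi(\lambda)\to\Phi(\lambda')$.

Write $E_{v,e}=j_{v,e}(H)$. We need two facts, both read off from the table.

**(E1)** If $e\ne e'$, then $E_{v,e}\cap E_{v,e'}=1$.

**(E2)** Each of the subsets $\{1\}$, $\kappa(H)$, $E_{v,e}$ and $E_{v,e}E_{v,e'}$ of $A_v$ is defined by a system of coordinate equations of the forms $x_i=1$, $x_i=x_j$ and $x_3=\lambda(x_j)$. The same system works for every $\lambda$.

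For example, at $v_1$ the products for the colour pairs $\{a,b\}$, $\{a,c\}$ and $\{b,c\}$ are defined by $x_3=1$, $x_3=\lambda(x_2)$ and $x_3=\lambda(x_1)$ respectively. At $v_0$, replace $\lambda$ by the identity. At the other vertices these products are all of $A_v$.

## 3. An action on a CAT(−1) complex

Let $Y$ be the cone on $K$, with apex $o$, together with a subdivided arc from $v$ to $v_0$ for each $H$-factor $\kappa:H\to A_v$. Assign groups to the cells of $Y$ as follows:

- $A_v$ to the vertex $v$;
- $H$ to each edge of $K$, with the embeddings $j_{v,e}$;
- $H$ to each arc, with the embeddings $\kappa$ and $\iota$;
- the trivial group to each cell containing $o$.

This is a complex of groups with fundamental group $\Phi(\lambda)$. Metrize each triangle as the hyperbolic triangle with angle $\pi/6$ at $o$ and angles $\pi/3$ at the other two vertices. Give the arcs length 1.

**Lemma 1.** *The groups $A_v$ embed in $\Phi(\lambda)$, which acts on a CAT(−1) complex $X(\lambda)$ with quotient $Y$. The cell stabilizers are the conjugates of the assigned groups, and they fix their cells pointwise.*

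*Proof.* By [BH, III.$\mathcal C$.4.17 and II.5.6], it suffices to show that the vertex links of the local developments have no circuit shorter than $2\pi$.

The link at $o$ is $K$ with edges of length $\pi/6$, and $K$ has girth at least 12.

The link at $v$ consists of isolated points, which come from the arcs and are indexed by cosets of $H$-factors, and a bipartite graph. The vertices of this graph are the elements $g\in A_v$ and the cosets $gE_{v,e}$, the latter labelled by $e$. An edge of length $\pi/3$ joins $g$ to $gE_{v,e}$. By (E1) there are no 4-cycles, so every circuit has at least six edges. ∎

A morphism $\lambda\to\lambda'$ induces an equivariant map $X(\lambda)\to X(\lambda')$ over $Y$, which is isometric on each cell.

**Lemma 2.** *Given $x,y\in X(\lambda)$, there are finitely many non-trivial elements of $H$ and $L$ such that every morphism killing none of them preserves the distance $d(x,y)$.*

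*Proof.* The geodesic $[x,y]$ is a finite concatenation of segments, each lying in a cell. At each break point $p$, its two directions $\xi,\eta$ are at distance at least $\pi$ in the link. Local geodesics in a CAT(−1) space are geodesics, so it suffices to preserve these finitely many inequalities.

If $p$ does not lie over $K$, its link is mapped isomorphically.

If $p$ lies over the interior of an edge of $K$, its link consists of arcs of length $\pi$ with common endpoints, indexed by $H$. It suffices to keep at most two of these arcs distinct, which requires at most one element of $H$ to survive.

Suppose $p$ lies over a vertex $v$. For each of $\xi,\eta$, choose a closed edge or an isolated point of the link containing it. A path shorter than $\pi$ traverses at most two full edges. So it suffices to preserve the combinatorial distances, truncated at 3, among the at most four vertices of the chosen cells.

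For vertices of the link, equality, adjacency and having a common neighbour are expressed by membership in the sets of (E2). For instance, $gE_{v,e}$ and $g'E_{v,e'}$ have a common neighbour exactly when $g^{-1}g'\in E_{v,e}E_{v,e'}$. Thus we need to preserve finitely many non-memberships. Each is the failure of an equation, and is witnessed by one non-trivial element of $H$ or $L$. ∎

**Corollary 3.** *If $\phi$ and $\psi$ are injective, then $X(\lambda)\to X(\lambda')$ is an isometric embedding and $\Phi(\lambda)\to\Phi(\lambda')$ is injective. Moreover, $\Phi(\lambda)\cap\iota(H')=\iota(\phi H)$.*

*Proof.* The first claim is Lemma 2. The second follows because lifts of $o$ have trivial stabilizers. For the third, an element of $\Phi(\lambda)\cap\iota(H')$ fixes the standard lift of $v_0$ in $X(\lambda')$, hence in $X(\lambda)$. It therefore lies in $A_{v_0}$. ∎

**Lemma 4.** *Elements $h,h'\in H$ are conjugate in $H$ if and only if $\iota(h)$ and $\iota(h')$ are conjugate in $\Phi(\lambda)$.*

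*Proof.* Let $g\ne1$ fix a vertex $z$ lying over $v\in K$. Then $g$ determines a conjugacy class in $A_v$. Let $C(g,z)$ be the set of $H$-conjugacy classes of its non-trivial coordinates in the $H$-factors.

If $g$ fixes a lift of an edge of $K$ or of an arc, it corresponds to some element $k\neq1$ of that cell's group $H$. By the table, $C(g,z)=\{[k]\}$ at both ends. The fixed set of $g$ is convex and avoids the cells with trivial stabilizer, so it is a connected graph lying over $K$ and the arcs.

Hence $C(g,z)$ is independent of $z$, and is a conjugacy invariant of $g$. For $g=\iota(h)$ it equals $\{[h]\}$. ∎

## 4. Finite quotients

Let $\mathcal{QVH}$ be the smallest class of hyperbolic groups that contains the trivial group and is closed under:

- passing to finite-index overgroups;
- amalgams and HNN extensions over finitely generated subgroups that are quasiconvex in the resulting hyperbolic group.

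Wise proved that every group in $\mathcal{QVH}$ is virtually compact special ([W2, Theorem 13.3]; see also [AGM, Theorem 10.2]). Its quasiconvex subgroups are therefore separable [HW]. In particular it is residually finite.

**Lemma 5.** *If $H$ and $L$ are finite, then $\Phi(\lambda)\in\mathcal{QVH}$.*

*Proof.* For a set $U$ of vertices of $K$, let $K_U$ be the induced subgraph. Let $\Psi_U$ be the quotient of $\ast_{v\in U}A_v$ by the relations (1) belonging to edges of $K_U$. The proof of Lemma 1 applies to the cone on $K_U$. So $\Psi_U$ acts properly and cocompactly on a CAT(−1) complex $X_U$, and is hyperbolic.

We show that $\Psi_U\in\mathcal{QVH}$ by induction on $|U|$. If $K_U$ has no edges, then $\Psi_U$ is a free product of finite groups, and the claim holds.

Otherwise (Cut) gives a partition $U=U_1\sqcup U_2$ into non-empty sets, joined by edges $e_1,\dots,e_m$ whose midpoints are pairwise at distance at least 12. Let $C$ be the free product of $m$ copies of $H$, one for each $e_i$. By its presentation, $\Psi_U$ is the pushout of
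$$\Psi_{U_1}\longleftarrow C\longrightarrow\Psi_{U_2}.$$

The segments from $o$ to the midpoints of the $e_i$ form a star of groups, with $H$ at the leaves and trivial groups elsewhere. Its fundamental group is $C$, and its Bass–Serre tree $T$ maps equivariantly to $X_U$. This map sends geodesics to local geodesics:

- At a lift of $o$, distinct segments are at distance at least $12\cdot\pi/6$ in the link.
- At a lift of a midpoint, distinct segments lie in distinct triangles and are perpendicular to the common edge, so they meet at angle $\pi$.

Hence $T\to X_U$ is an isometric embedding. Since $C$ acts freely on the vertices of $T$ over $o$, it embeds in $\Psi_U$. Since it acts cocompactly on the convex subset $T$, it is quasiconvex. Thus $\Psi_U=\Psi_{U_1}\ast_C\Psi_{U_2}\in\mathcal{QVH}$.

Finally, $\Phi(\lambda)$ is obtained from $\Psi_{V(K)}$ by HNN extensions over finite subgroups. These preserve hyperbolicity, and finite subgroups are quasiconvex. ∎

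**Proposition 6.** *If $H$ and $L$ are residually finite, so is $\Phi(\lambda)$.*

*Proof.* Let $g\neq1$ and let $x$ be a lift of $o$, so that $gx\ne x$. Take the finitely many elements that Lemma 2 provides for $x$ and $gx$.

Choose a finite quotient $\bar L$ of $L$ in which those belonging to $L$ survive. Then choose a finite quotient $\bar H$ of $H$ in which those belonging to $H$ survive and through which $H\to\bar L$ factors.

The image of $g$ in $\Phi(\bar H\to\bar L)$ moves the image of $x$, so it is non-trivial. This group is residually finite by Lemma 5. ∎

For a subgroup $P\le G$, define
$$P^+=\Phi(P\hookrightarrow G),\qquad G^+=\Phi(\mathrm{id}_G).$$
Corollary 3 gives
$$P^+\le G^+,\qquad P^+\cap\iota(G)=\iota(P).\tag{2}$$

**Proposition 7.** *If $\hat P\to\hat G$ is an isomorphism, so is $\widehat{P^+}\to\widehat{G^+}$. If $\hat P\to\hat G$ is not surjective, neither is $\widehat{P^+}\to\widehat{G^+}$.*

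*Proof.* An inclusion induces an isomorphism of profinite completions exactly when every homomorphism from the subgroup to a finite group extends uniquely to the larger group.

Assume this for $P\le G$, and consider a homomorphism $P^+\to S$ with $S$ finite. Profinite completion commutes with finite direct products, so the restriction to each vertex group extends uniquely to the corresponding vertex group of $G^+$. Keep the images of the letters $t_\kappa$. Each relation in (1) now asserts the equality of two homomorphisms $G\to S$. They agree on $P$, so they agree on $G$. This gives a unique extension to $G^+$.

For the second claim, choose an epimorphism $q:G\to S$ with $S$ finite and $S_0=q(P)\ne S$. The induced epimorphism $G^+\to\Phi(\mathrm{id}_S)$ maps $P^+$ onto $\Phi(S_0\hookrightarrow S)$. By Corollary 3 this is a proper subgroup acting cocompactly on a convex subcomplex. So it is quasiconvex, and by Lemma 5 it lies in a proper subgroup of finite index. ∎

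## 5. Raising finiteness length

A *null system* over a group $A$ is a directed system $M=(M_i)$ of $\mathbb ZA$-modules with $\varinjlim M_i=0$. Put
$$\mathcal H^j(A;M)=\varinjlim H^j(A;M_i).$$
The Bieri–Eckmann criterion [Bi, Theorem 1.3] says that $A$ is of type $FP_k$ if and only if $\mathcal H^j(A;M)=0$ for all $j\le k$ and all null systems $M$. Direct limits are exact, so we may take direct limits of spectral sequences.

Fix $k\ge1$. For a group $A$ of type $FP_k$, choose an exact sequence
$$0\to Z_A\to C_k\to\dots\to C_0\to\mathbb Z\to0$$
with each $C_j$ a finitely generated free $\mathbb ZA$-module. Then $H^{k+1}(A;M_i)$ is the cokernel of $\mathrm{Hom}_A(C_k,M_i)\to\mathrm{Hom}_A(Z_A,M_i)$. For a null system, the first of these terms has limit zero. Hence, naturally in $M$,
$$\mathcal H^{k+1}(A;M)=\varinjlim\mathrm{Hom}_A(Z_A,M_i)\ \subseteq\ \varinjlim\mathrm{Hom}_{\mathbb Z}(Z_A,M_i).\tag{3}$$
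In particular, an inclusion of null systems induces an injection on $\mathcal H^{k+1}(A;-)$.

**Lemma 8.** *Let $A$ and $B$ be of type $FP_k$, and let $M$ be a null system over $A\times B$. Every $\omega\in\mathcal H^{k+1}(A\times B;M)$ is a sum of inflated classes*
$$\omega=\inf\omega_A+\inf\omega_B,\qquad\omega_A\in\mathcal H^{k+1}(A;M^B),\quad\omega_B\in\mathcal H^{k+1}(B;M^A).$$
*The restrictions $\omega|_A$ and $\omega|_B$ are the images of $\omega_A$ and $\omega_B$ under the inclusions of coefficients. If both restrictions vanish, then $\omega=0$.*

*Proof.* Use (3) to represent $\omega|_B$ by a $B$-map $\theta:Z_B\to M_i$. The class $\omega|_B$ is invariant under $A$, which acts through the coefficients. So for each $\alpha\in A$, the map $\alpha\theta-\theta$ becomes zero at some later index.

The group $A$ is finitely generated. After increasing $i$, we may therefore assume that $\theta$ takes values in $M_i^A$. This defines $\omega_B$, and $\omega-\inf\omega_B$ restricts to zero on $B$.

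Consider the limit of the Lyndon–Hochschild–Serre spectral sequences,
$$E_2^{pq}=\varinjlim H^p\bigl(A;H^q(B;M_i)\bigr)\ \Longrightarrow\ \mathcal H^{p+q}(A\times B;M).$$
For $q\le k$ the system $H^q(B;M_i)$ is null, so $E_2^{pq}=0$ whenever $p,q\le k$. In total degree $k+1$, only the positions $(k+1,0)$ and $(0,k+1)$ remain. Thus the kernel of restriction to $B$ is the image of inflation from $A$. This gives $\omega_A$.

A class of positive degree inflated from one factor restricts to zero on the other, which gives the description of the restrictions. The last assertion follows from the injectivity noted after (3). ∎

**Proposition 9.** *Let $k\geq1$. If $H$ is of type $FP_k$ and $L$ is of type $FP_{k+1}$, then $\Phi=\Phi(\lambda)$ is of type $FP_{k+1}$.*

*Proof.* Let $M$ be a null system over $\Phi$.

*Step 1: reduction to the vertex groups.* The action on the contractible complex $X(\lambda)$ gives a spectral sequence [Br, VII.7]
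$$E_1^{pq}=\bigoplus_\sigma\mathcal H^q(\Phi_\sigma;M)\ \Longrightarrow\ \mathcal H^{p+q}(\Phi;M),$$
where $\sigma$ runs over the finitely many orbits of $p$-cells. All stabilizers are of type $FP_k$, so the rows $q\le k$ vanish.

Hence $\mathcal H^j(\Phi;M)=0$ for $j\le k$. Moreover, a class $\omega\in\mathcal H^{k+1}(\Phi;M)$ vanishes if it restricts to zero on every vertex stabilizer. Each stabilizer is conjugate into some $A_v$, so it remains to show that $\omega|_{A_v}=0$ for all $v$.

*Step 2: an additive invariant.* Put $W=\varinjlim\mathrm{Hom}_{\mathbb Z}(Z_H,M_i)$. For a homomorphism $f:H\to\Phi$, let $\mu(f)\in W$ be the image of $f^*\omega\in\mathcal H^{k+1}(H;f^*M)$ under (3). The abelian group $W$ does not depend on $f$, and $\mu(f)=0$ if and only if $f^*\omega=0$.

Suppose $f,g:H\to\Phi$ have commuting images, and let $fg$ be their pointwise product. We claim that
$$\mu(fg)=\mu(f)+\mu(g).\tag{4}$$

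Pull $\omega$ back along $(x,y)\mapsto f(x)g(y)$, and write the result as $\inf\omega_1+\inf\omega_2$ by Lemma 8. The images of $\omega_1$ and $\omega_2$ in $W$ are $\mu(f)$ and $\mu(g)$. The diagonal $H\to H\times H$ followed by either projection is the identity. So the pullback of $\inf\omega_r$ along the diagonal is obtained from $\omega_r$ by inclusion of coefficients alone, and has the same image in $W$. This proves (4).

*Step 3: conservation of flow.* For an edge $e=vw$ of $K$, the maps $j_{v,e}$ and $j_{w,e}$ define the same homomorphism $H\to\Phi$. Write $\mu_e$ for its invariant. If $e_a,e_b,e_c$ are the edges at $v$, put
$$\partial(v)=\mu_{e_c}-\mu_{e_a}-\mu_{e_b}.$$
Every edge has one black end and one white end, so
$$\sum_{v\text{ black}}\partial(v)=\sum_{v\text{ white}}\partial(v).$$

By (4) and the table in §2:

- $\partial(v)=0$ for $v\ne v_0,v_1$;
- $\partial(v_0)=\mu(\iota)$;
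- $\partial(v_1)$ is the invariant of a homomorphism that factors through $L$, so it is zero because $\mathcal H^{k+1}(L;M)=0$.

Therefore $\mu(\iota)=0$, that is, $\omega$ vanishes on $\iota(H)$. Every $H$-factor is conjugate to $\iota(H)$, so $\omega$ vanishes on all of them. It also vanishes on $L$. Lemma 8, applied twice at $v_0$ and $v_1$, shows that $\omega$ vanishes on every $A_v$. ∎

**Lemma 10.** *For every $j$, the group $H_{j+1}(\Phi(\lambda);\mathbb Z)$ maps onto $H_j(H;\mathbb Z)$.*

*Proof.* Let $\Phi_0$ be defined like $\Phi(\lambda)$, but omitting $t_\iota$ and its relations. Then $\Phi(\lambda)$ is the HNN extension of $\Phi_0$ in which $t_\iota$ centralizes $\iota(H)\cong H$. In the Mayer–Vietoris sequence
$$H_{j+1}(\Phi(\lambda))\to H_j(H)\to H_j(\Phi_0),$$
the second map is $\iota_*-\iota_*=0$. ∎

## 6. Non-positive curvature of the ambient group

Call a group *NPC* if it is the fundamental group of a finite non-positively curved piecewise Euclidean complex. Such a group is of type $F$ and has solvable conjugacy problem [BH, III.$\Gamma$.1.12].

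**Proposition 11.** *If $G$ is NPC, so is $G^+$.*

*Proof.* Let $G=\pi_1(B,*)$, with $B$ such a complex. Realize each $A_v$ by $B_v=B^2$ or $B^3$.

Since $\lambda=\mathrm{id}$, each map $j_{v,e}$ or $\kappa$ is realized by a map $B\to B_v$ that is the identity in $r$ coordinates and constant at $*$ in the others. For each edge of $K$ and each arc of $Y$, the number $r$ is the same at both ends. In particular, it is 3 at both ends of the edge $v_0v_1$.

For each edge and each arc, use these maps to attach a cylinder $(\sqrt r\,B)\times[0,1]$, where $\sqrt r\,B$ denotes $B$ with its metric scaled by $\sqrt r$. The attaching maps are isometric embeddings. So the resulting space $Z$ is non-positively curved, and each $B_v$ is locally convex in it [BH, II.11]. After subdivision, $Z$ is a finite piecewise Euclidean complex.

The segments $\{*\}\times[0,1]$ over the edges of $K$ form a copy of $K$ in $Z$. Attach a cone to this copy, made of Euclidean triangles with base 1, apex angle $\pi/6$ and base angles $5\pi/12$. By van Kampen's theorem, the new complex has fundamental group $G^+$.

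We check the curvature along the cone. At the apex, every circuit in the link has length at least $2\pi$. At an interior point of an edge of $K$, we have locally glued a half-plane along a geodesic, which preserves non-positive curvature.

It remains to consider the base point of $B_v$. Let $\Lambda$ be its link in $Z$, a CAT(1) complex. For an edge $e$ of $K$ at $v$, let $\Lambda_e\subset\mathrm{Lk}(*,B_v)$ be the set of directions tangent to the attached copy of $B$. The cylinder over $e$ contributes to $\Lambda$ a spherical cone on $\Lambda_e$ of radius $\pi/2$. Its apex $\epsilon_e$ is the direction of $e$.

A direction in $\Lambda_e$ has components of length $1/\sqrt r$ in the $r$ relevant coordinates, and zero in the others. By the table, for $e\ne e'$ the angle between directions in $\Lambda_e$ and $\Lambda_{e'}$ has cosine at most $1/\sqrt2$. Since $B_v$ is locally convex in $Z$, it follows that
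$$d_\Lambda(\epsilon_e,\epsilon_{e'})\ge\frac\pi2+\frac\pi4+\frac\pi2=\frac{5\pi}4.$$

The cone on $K$ adds to $\Lambda$ a tripod with legs of length $5\pi/12$ and feet at the three points $\epsilon_e$. The new link is locally CAT(1). An embedded circle not contained in $\Lambda$ traverses two legs, so its length is at least
$$\frac{5\pi}6+\frac{5\pi}4>2\pi.$$
Since $\Lambda$ is CAT(1), the new link has no isometrically embedded circle shorter than $2\pi$. It is therefore CAT(1) by [BH, II.5.4], and the link condition holds. ∎

## 7. Proofs of the theorems

### The starting pair

Bridson [B1, Theorem 3.1] constructs a recursive sequence of finite presentations of groups $Q_i$ with these properties:

- each $Q_i$ is of type $F$, has no non-trivial finite quotient, and has $H_2(Q_i;\mathbb Z)=0$;
- the set $\{i:Q_i=1\}$ is not recursive;
- if $Q_i\neq1$, then $Q_i$ has unsolvable word problem.

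Let $Q$ be one of these groups. It is torsion-free. Add three empty relators to its presentation and apply the Rips construction [R]. This effectively gives an exact sequence
$$1\to N\to\Gamma\xrightarrow{\ \pi\ }Q\to1,\qquad N=\langle y,z\rangle,\quad y\neq1.$$
Here $\Gamma$ has a finite $C'(1/6)$ presentation without proper powers, and three of its relators are words in $y,z$ alone.

The presentation complex is aspherical, and $\Gamma$ is torsion-free and hyperbolic. It acts freely and cocompactly on a CAT(0) cube complex [W1], so it is NPC, and it is residually finite by [A]. Since $\hat Q=1$ and $H_2(Q;\mathbb Z)=0$, the map $\hat N\to\hat\Gamma$ is an isomorphism [B2, Theorem A].

Let $\rho:\Gamma*\langle s\rangle\to\Gamma$ be the retraction killing $s$. Put
$$G^{(2)}=\Gamma\times(\Gamma*\langle s\rangle),\qquad P^{(2)}=\{(g,g')\in G^{(2)}:\pi(g)=\pi\rho(g')\}.$$

**Lemma 12.** *The inclusion $P^{(2)}\le G^{(2)}$ is a Grothendieck pair of finitely presented groups, and $G^{(2)}$ is NPC. If $Q=1$, then $P^{(2)}=G^{(2)}$. If $Q\ne1$, then $H_3(P^{(2)};\mathbb Z)$ is not finitely generated, and the conjugacy and membership problems for $P^{(2)}$ are unsolvable.*

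*Proof.* The group $G^{(2)}$ is NPC and residually finite because $\Gamma$ is. It clearly equals $P^{(2)}$ when $Q=1$.

*Profinite completions.* Put $\Sigma=\{(\rho(g),g)\}\cong\Gamma*\langle s\rangle$. Then
$$P^{(2)}=(N\times1)\rtimes\Sigma,\qquad G^{(2)}=(\Gamma\times1)\rtimes\Sigma.$$
Given a homomorphism from $P^{(2)}$ to a finite group, its restriction to $N$ extends uniquely to $\Gamma$. By uniqueness, the extension is still $\Sigma$-equivariant. So the homomorphism extends uniquely to $G^{(2)}$, and we have a Grothendieck pair.

*Finite presentation.* The fibre product $D=P^{(2)}\cap(\Gamma\times\Gamma)$ is finitely presented by the 1-2-3 Theorem [BBMS], because $N$ is finitely generated, $\Gamma$ is finitely presented and $Q$ is of type $F_3$. The semidirect product decomposition gives
$$P^{(2)}=\langle D,s\mid[s,N\times1]=1\rangle.$$
Thus $P^{(2)}$ is finitely presented. As in Lemma 10, $H_3(P^{(2)})$ maps onto $H_2(N)$.

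*Homology.* Suppose $Q\ne1$, so that $Q$ is infinite. In the presentation complex of $\Gamma$, the edges $y,z$ and the three extra 2-cells form a subcomplex carrying a non-zero 2-cycle. This subcomplex has infinitely many disjoint lifts to the cover with fundamental group $N$. That cover is a 2-dimensional $K(N,1)$, so $H_2(N)$ has infinite rank.

*Decision problems.* We follow [B1, §2]. The centralizer of $y$ in $\Gamma*\langle s\rangle$ equals its centralizer in $\Gamma$, which is infinite cyclic. Its image in $Q$ is finite, hence trivial. So the centralizer of $(y,y)$ in $G^{(2)}$ lies in $P^{(2)}$.

Let $w$ be a word in the generators of $\Gamma$. The element
$$(wyw^{-1},y)=(w,w)(y,1)(w,w)^{-1}(1,y)$$
can be written effectively in generators of $P^{(2)}$. By the previous paragraph, it is conjugate to $(y,y)$ in $P^{(2)}$ if and only if $(w,1)\in P^{(2)}$. This holds if and only if $\pi(w)=1$, which is undecidable. ∎

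### Proof of Theorems A and B(1)

For $m\geq 2$, define
$$P^{(m+1)}=(P^{(m)})^+\ \le\ G^{(m+1)}=(G^{(m)})^+.$$
Starting from Lemma 12, induction on $m$ gives the following.

- $G^{(m)}$ is NPC, hence of type $F$, by Proposition 11.
- $P^{(m)}\le G^{(m)}$ is a Grothendieck pair, by Propositions 6 and 7.
- $P^{(m)}$ is finitely presented by (1), and of type $FP_m$ by Proposition 9. Hence it is of type $F_m$.
- If $Q=1$, then $P^{(m)}=G^{(m)}$.
- If $Q\neq1$, then $H_{m+1}(P^{(m)};\mathbb Z)$ is not finitely generated, by Lemma 10. So $P^{(m)}$ is not of type $FP_{m+1}$ and is not isomorphic to $G^{(m)}$.
- If $Q\ne1$, the conjugacy problem in $P^{(m)}$ is unsolvable by Lemma 4, and the membership problem is unsolvable by (2).

Taking $m=n$ and any non-trivial $Q=Q_i$ proves Theorem A.

A finite presentation of $G^{(n)}$ and a finite generating set of $P^{(n)}$ are computed effectively from the presentation of $Q$. Letting $Q$ run through the sequence $Q_i$ proves Theorem B(1). ∎

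### Proof of Theorem B(2)

Bridson and Wilton [BW, Theorem A] give a recursive sequence of explicit monomorphisms $u_i:P_i\to G_i$ between residually finite groups given by finite presentations. Each $G_i$ is a direct product of two hyperbolic groups, so it is of type $F_\infty$. Each $\hat u_i$ is either an isomorphism or not surjective, and no algorithm decides which.

Apply the operation $+$ to these pairs $n-2$ times. This is effective on finite presentations. It preserves injectivity by Corollary 3, residual finiteness by Proposition 6, and each of the two alternatives by Proposition 7. By Proposition 9, the ambient groups remain of type $F_\infty$ and the subgroups become of type $F_n$. ∎

### Proof of Theorem C

Apply the embedding $\iota:H\to\Phi(H\to1)$ repeatedly, $n-1$ times in all. Each step preserves finite presentability, residual finiteness (Proposition 6) and non-conjugacy (Lemma 4). Each step raises $FP_k$ to $FP_{k+1}$ (Proposition 9).

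Every finite quotient $\bar H$ of $H$ embeds in the residually finite quotient $\Phi(\bar H\to1)$ of $\Phi(H\to1)$, and hence in a finite quotient of it, compatibly with $\iota$. So each step induces an injection of profinite completions. ∎

## References

[A] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AGM] I. Agol, D. Groves, J. Manning, *An alternate proof of Wise's Malnormal Special Quotient Theorem*, arXiv:1405.0726.

[BBMS] G. Baumslag, M. Bridson, C. Miller, H. Short, *Fibre products, non-positive curvature, and decision problems*, Comment. Math. Helv. 75 (2000).

[BDH] G. Baumslag, E. Dyer, A. Heller, *The topology of discrete groups*, J. Pure Appl. Algebra 16 (1980).

[Bi] R. Bieri, *Homological dimension of discrete groups*, Queen Mary College Mathematics Notes, 2nd ed., 1981.

[B1] M. Bridson, *Decision problems and profinite completions of groups*, arXiv:0810.0390.

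[B2] M. Bridson, *The Schur multiplier, profinite completions and decidability*, Bull. London Math. Soc. 42 (2010).

[BG] M. Bridson, F. Grunewald, *Grothendieck's problems concerning profinite completions and representations of groups*, Ann. of Math. 160 (2004).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BR] M. Bridson, A. Reid, *Nilpotent completions of groups, Grothendieck pairs, and four problems of Baumslag*, arXiv:1211.0493.

[BW] M. Bridson, H. Wilton, *The isomorphism problem for profinite completions of residually finite groups*, arXiv:1401.2790.

[Br] K. Brown, *Cohomology of groups*, Springer, 1982.

[CW] O. Cotton-Barratt, H. Wilton, *Conjugacy separability of 1-acylindrical graphs of free groups*, Math. Z. 272 (2012).

[E] D. Echtler, *Grothendieck pairs, functors and profinite invariants*, arXiv:2610.38991.

[EC] *Every countable group embeds in a group of type $\mathrm{FP}_n$*, arXiv:2609.37562.

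[HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[Le] I. Leary, *Subgroups of almost finitely presented groups*, Math. Ann. 372 (2018).

[Lu] A. Lubotzky, *Finiteness properties and profinite completions*, Bull. London Math. Soc. 46 (2014).

[PT] V. Platonov, O. Tavgen', *On Grothendieck's problem of profinite completions of groups*, Soviet Math. Dokl. 33 (1986).

[R] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).

[W1] D. Wise, *Cubulating small cancellation groups*, Geom. Funct. Anal. 14 (2004).

[W2] D. Wise, *The structure of groups with a quasiconvex hierarchy*, Ann. of Math. Studies 209, 2021.
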